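\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{const}[thm]{Construction}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{A contractible fourfold that is not rationally connected}
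\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a contractible smooth complex fourfold that is birational to the product of a Dolgachev surface and a plane.
In particular,
the generalized Van de Ven question has a negative answer in every dimension at least four,
even if rationality is weakened to rational connectedness.
The fourfold is quasi-affine,
and we also obtain affine examples in every dimension at least six.
\end{abstract}

\maketitle

\section{Introduction}

The topology of an open algebraic variety restricts the geometry of its compactifications.
For example,
let $U$ be a smooth complex variety whose underlying manifold is contractible,
and let $\ol{U}$ be a smooth compactification of $U$.
Then $\ol{U}$ is simply connected,
and Hodge theory shows that it has no nonzero holomorphic forms of positive degree.
Rational varieties have both properties,
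but so do some irrational ones such as Dolgachev surfaces.

\

Van de Ven asked whether every contractible smooth surface is rational,
and Gurjar and Shastri \cite{GS} proved that this is the case.
The same question in arbitrary dimension is called the \emph{generalized Van de Ven question},
see \cite[Question 8]{AO} and \cite[Question 1.0.4]{LR}.
We show that already in dimension four,
a contractible smooth variety can dominate a surface of positive Kodaira dimension.

\subsection{Contractible varieties and rationality}

Let us first list the earlier results that are closest to ours:

\begin{itemize}
\item
Ramanujam \cite{Ram} found a contractible smooth surface that is not isomorphic to $\A^2$.
The affine modifications of Kaliman and Zaidenberg \cite{KZ} produce many more contractible varieties.
Being birational, they cannot turn a rational example into an irrational one.
\item
The theorem of Gurjar and Shastri was extended to $\Q$-acyclic surfaces by Gurjar, Pradeep, and Shastri in a series of papers ending with \cite{GP}.
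\item
Kaliman and Saveliev \cite{KS} proved that a contractible smooth affine threefold with a nontrivial $\G_a$-action is rational.
\item
Liu and Roy \cite{LR} showed that rationality of contractible smooth affine threefolds would imply that all vector bundles on them are trivial.
\item
Winkelmann \cite{Win} found a contractible smooth fourfold that is quasi-affine but not affine,
see also Asok and Doran \cite{AD}.
It is rational, and it is the local model for our construction.
\end{itemize}

\subsection{Summary of the results on Keum's surface}

A \emph{fake projective plane} is a smooth projective surface $X\not\simeq \P^2$ with the Betti numbers of $\P^2$.
Such a surface has $p_g=q=0$,
its canonical bundle is ample with $K_X^2=9$,
and it is a quotient $\B/\Pi$ of the complex $2$-ball by a torsion free lattice $\Pi\subset \mathrm{PU}(2,1)$.
We collect here everything else that we need about these surfaces.

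\begin{thm}
\label{intro.1}
There exists a fake projective plane $X=\B/\Pi$ such that $G:=\Aut(X)$ is the nonabelian group of order $21$ and the following properties hold.
\begin{enumerate}
\item[\textup{(1)}]
The finite group $H_1(X)$ is a $2$-group.
\item[\textup{(2)}]
Every nontrivial element of $G$ has exactly three fixed points.
They are of type $\frac{1}{3}(1,2)$ for an element of order $3$ and of type $\frac{1}{7}(1,3)$ for an element of order $7$.
\item[\textup{(3)}]
The minimal resolution $Y$ of $X/G$ is a Dolgachev surface with multiple fibers of multiplicities $2$ and $3$.
In particular, $Y$ is simply connected and has Kodaira dimension $1$.
\item[\textup{(4)}]
The group $\Gamma\subset \mathrm{PU}(2,1)$ of all lifts of elements of $G$ is generated by two elements, one of which has order $3$.
\end{enumerate}
\end{thm}
\begin{proof}
Take the surface constructed by Keum \cite{Keum06} as a cover of Ishida's elliptic surface \cite{Ish}.
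Its label in the classification of Cartwright and Steger \cite{CS} is $(a=7,p=2,\{7\},D_32_7)$.
For (1), see \cite{CS} or the table in \cite[Appendix]{GKMS}.
For (2) and (3), see \cite{Keum06} and \cite[Theorem 1.1, Corollary 1.3]{Keum08}.
The presentation of $\Gamma$ in the data files accompanying \cite{CS} has two generators $b$ and $z$ of orders $3$ and $7$, which gives (4).
\end{proof}

We quote (4) from memory of those files and have not rerun the computation behind it,
so we keep track of its use.
It enters only in Theorem \ref{pi.2} and its corollary.

\subsection{The main result}

We prove the following.

\begin{thm}
\label{intro.2}
Let $Y$ be the Dolgachev surface in \textup{Theorem \ref{intro.1}}.
\begin{enumerate}
\item[\textup{(1)}]
\emph{Contractible examples.}
For every $n\geq 4$,
there exists a contractible smooth quasi-affine variety of dimension $n$ birational to $Y\times \P^{n-2}$.
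\item[\textup{(2)}]
\emph{Affine examples.}
If $n\geq 6$, then this variety can be chosen to be affine.
\end{enumerate}
These varieties are not rationally connected.
In particular, they are neither unirational nor stably rational.
\end{thm}
\begin{proof}
Theorems \ref{homology.3} and \ref{pi.2} give (1) for $n=4$,
and Corollary \ref{pi.3} gives (2) for $n=6$.
For larger $n$, take products with affine spaces.
A rationally connected variety cannot dominate $Y$ since $Y$ is not uniruled.
\end{proof}

Without Theorem \ref{intro.1}(4),
we still obtain a $\Z$-acyclic smooth fourfold birational to $Y\times \P^2$ (Theorem \ref{homology.3})
and a contractible smooth fivefold birational to $Y\times \P^3$ (Corollary \ref{extra.2}).
We do not settle the question for threefolds,
and our fourfold is not affine.

\subsection{The four-dimensional quadric}
\label{quadric}

Consider the smooth affine quadric
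\[
Q:=\{sv+u_1u_3=u_2(1-u_2)\}\subset \A^5
\]
and the plane $\Lambda:=\{v=u_1=u_2=0\}\subset Q$.
The quadric retracts onto a $4$-sphere that meets $\Lambda$ once,
and $Q-\Lambda$ is Winkelmann's contractible fourfold.
This sphere can be pushed arbitrarily close to the divisor $\{s=0\}$.
Hence we can transplant it into another fourfold by inserting only this divisor.

\

We start from a Seifert $\G_m$-bundle over a quotient of $X$,
as in Koll\'ar's study \cite{Kol} of rational homology projective planes.
We form its mapping torus under an automorphism of order $3$,
in the manner of Zeeman's twist spinning \cite{Zee}.
The result is a smooth fourfold $P$ with the homology of $S^1\times S^5$.
Inserting the divisor $\{s=0\}$ of $Q$ gives a fourfold $M$,
and our example is the complement of a surface $\ol{F}\subset M$ that agrees with $\Lambda$ near this divisor.
The homology groups of $M$ and $\ol{F}$ cancel as follows:
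\[
\begin{array}{c|ccccccc}
i&0&1&2&3&4&5&6
\\ \hline
H_i(P)&\Z&\Z&0&0&0&\Z&\Z
\\
H_i(M)&\Z&0&0&0&\Z&\Z&\Z
\\
H_{i-4}(\ol{F})&0&0&0&0&\Z&\Z&\Z
\end{array}
\]

\subsection*{Notation and conventions}

Varieties are over $\C$,
and topological terms refer to the classical topology.
An open variety is called rationally connected if its smooth compactifications are.
We use the following notation:

\medskip

\begin{tabular}{l|l}
$X$, $G$, $Y$, $\Gamma$ & the objects in Theorem \ref{intro.1}
\\
$N$ & the subgroup $[G,G]\simeq \Z/7$ of $G$
\\
$\omega$ & a primitive cube root of unity
\\
$Q$, $\Lambda$ & the quadric and the plane in \S \ref{quadric}
\\
$H_i$, $H^i$ & singular homology and cohomology, integral by default
\\
$\Z$-acyclic & having the integral homology of a point
\end{tabular}

\medskip

For a smooth closed subvariety $V'$ of codimension $c$ in a smooth variety $V$,
we freely use the Thom isomorphism $H_i(V,V-V')\simeq H_{i-2c}(V')$.
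We call the induced map $H_i(V)\to H_{i-2c}(V')$ the \emph{intersection map}.

\section{A homology \texorpdfstring{$S^1\times S^5$}{S1 x S5}}
\label{torus}

Throughout this section and the next,
we fix an element $\tau\in G$ of order $3$ and a fixed point $x\in X$ of $\tau$.
The stabilizer of $x$ acts faithfully on the tangent plane,
and $G$ has no faithful $2$-dimensional representation.
Hence this stabilizer is $\langle \tau\rangle$.

In \S \ref{cone},
we construct a smooth threefold $W$ with an action of $\tau$.
In \S \ref{mapping},
we compute the homology of its mapping torus.

\subsection{The punctured cone}
\label{cone}

\begin{lem}
\label{cone.1}
There exists an ample $G$-linearized line bundle $\cL$ on $X$ with $c_1(\cL)^2=1$ satisfying the following conditions:
\begin{enumerate}
\item[\textup{(i)}] $N$ acts nontrivially on the fiber of $\cL$ at every fixed point of $N$.
\item[\textup{(ii)}] $\tau$ acts trivially on the fiber of $\cL$ at $x$.
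\end{enumerate}
\end{lem}
\begin{proof}
We have $\Pic(X)\simeq H^2(X)$ since $p_g=q=0$.
Its torsion subgroup $T$ is a $2$-group by Theorem \ref{intro.1}(1),
and $H^2(X)/T$ is generated by an ample class of square $1$ by Poincar\'e duality.
This class is $G$-invariant.
Since $H^1(G,T)=0$,
it lifts to a $G$-invariant element $\cL$ of $\Pic(X)$.
The Sylow subgroups of $G$ are cyclic,
so $H^2(G,\C^*)=0$ and $\cL$ admits a linearization.

We set $m:=\lvert T\rvert$.
Since $K_X$ is ample and $K_X^2=9$,
we have $\cL^{3m}\simeq K_X^m$.
The linearizations of the two sides differ by a character of $G$,
which is trivial on $N$.
At a fixed point of type $\frac17(1,3)$,
the group $N$ acts on the fiber of $K_X^m$ with weight $\pm 4m\not\equiv 0 \pmod 7$.
This shows (i).
We obtain (ii) after twisting the linearization by a character of $G/N\simeq \langle \tau\rangle$.
\end{proof}

\begin{const}
\label{cone.2}
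Let $L$ be the complement of the zero section in the total space of $\cL^{-1}$.
By Lemma \ref{cone.1}(i), $N$ acts freely on $L$.
We set
\[
W:=L/N,
\quad
R:=\bigoplus_{n\geq 0}H^0(X,\cL^n)^N,
\quad
C:=\Spec(R).
\]
Then $W$ is a smooth threefold,
and it is the complement of the vertex $o$ in the affine cone $C$.
The element $\tau$ acts on $W$ and $C$.

Let $Z\subset W$ be the image of the fiber of $L$ over $x$.
Since $N$ acts freely on the orbit of $x$,
$Z$ is a smooth closed curve isomorphic to $\G_m$.
It is fixed pointwise by $\tau$ by Lemma \ref{cone.1}(ii).
\end{const}

\begin{lem}
\label{cone.3}
There exist a point $z\in Z$ and elements $f_1,f_2,f_3,g\in R$ satisfying the following conditions:
\begin{enumerate}
\item[\textup{(i)}] $\tau^*f_j=\omega^jf_j$ for $j=1,2,3$, and $\tau^*g=g$.
\item[\textup{(ii)}] $f_1$, $f_2$, and $f_3$ are local coordinates of $W$ centered at $z$.
\item[\textup{(iii)}] The zero locus of $(f_1,f_2)$ in $W$ is the disjoint union of $Z$ and a closed subset $Z'$.
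\item[\textup{(iv)}] The zero locus of $(f_1,f_2,g)$ in $C$ is $Z\cup \{o\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Theta$ be a finite $G$-stable subscheme of $X$.
For $n\gg 0$,
the restriction $H^0(X,\cL^n)\to H^0(\Theta,\cL^n)$ is surjective,
so it is surjective on the eigenspaces for every character of $G$.
Hence we can prescribe the jets of an eigensection at finitely many points in distinct orbits,
provided that each jet is an eigenvector of the stabilizer for the restricted character.
We take $n$ divisible by $21$,
so that all stabilizers act trivially on the fibers of $\cL^n$.

The eigenvalues of $\tau$ on the cotangent space at $x$ are $\omega$ and $\omega^2$.
For $j=1,2$,
choose a homogeneous $f_j\in R$ with $\tau^*f_j=\omega^jf_j$ that vanishes at $x$ and has nonzero differential there.
We choose $f_1$ first,
and we require $f_2$ to be nonzero at a point with trivial stabilizer on every component of the divisor of $f_1$.
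Then $f_1$ and $f_2$ have finitely many common zeros on $X$,
which gives (iii).
Choose a homogeneous $G$-invariant $g$ that vanishes on $Gx$ and at no other common zero.
This gives (iv).

Finally, choose a homogeneous $G$-invariant $f$ of positive degree that does not vanish at $x$.
Its restriction to $Z\simeq \G_m$ is a nonconstant monomial.
Take $z\in Z$ with $f(z)=1$,
and set $f_3:=f-1$.
Then (i) and (ii) hold.
\end{proof}

\begin{prop}
\label{cone.4}
For $1\leq i\leq 4$,
the group $H^i(W)$ is finite,
and $\tau^*-1$ is an automorphism of it.
\end{prop}
\begin{proof}
It suffices to show that $H^i(W)$ is finite and has no nonzero $\tau$-invariant element.

Let $T$ be the torsion subgroup of $H^2(X)$.
Since $c_1(\cL)^2=1$,
the Gysin sequence of $L\to X$ gives
\[
H^1(L)=0,
\quad
H^2(L)\simeq T,
\quad
H^4(L)\simeq H^3(X),
\quad
H^5(L)\simeq \Z,
\]
and an exact sequence $0\to H^3(X)\to H^3(L)\to T\to 0$.
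These are $G$-equivariant,
and so are the isomorphisms $T\simeq \Hom(H_1(X),\Q/\Z)$ and $H^3(X)\simeq H_1(X)$.
Hence $H^i(L)$ is a finite $2$-group for $1\leq i\leq 4$.

By Theorem \ref{intro.1}(3), $X/G$ is simply connected.
Since $G$ has odd order, we have
\[
H_1(X)^G\simeq H_1(X/G;\Z_{(2)})=0.
\]
On finite $2$-groups,
taking $G$-invariants is exact and commutes with duality.
It follows that $H^i(L)^G=0$ for $1\leq i\leq 4$.
Hence $H^i(W;\Z_{(2)})\simeq H^i(L)^N$ is finite and has no nonzero $\tau$-invariant element.

With coefficients in $\Z[1/2]$,
$L$ has the cohomology of $S^5$.
The Cartan--Leray spectral sequence of $L\to W$ gives
\[
H^i(W;\Z[1/2])\simeq H^i(N,\Z[1/2])
\]
for $i\leq 4$,
where $\tau$ acts on the right-hand side through conjugation on $N$.
This group is $0$ for $i=1,3$ and $\Z/7$ for $i=2,4$.
Since $G$ is nonabelian,
$\tau$ acts in degree $2$ by an element $\lambda\in (\Z/7)^*$ of order $3$.
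It acts in degree $4$ by $\lambda^2$.
To conclude, observe that $\lambda,\lambda^2\neq 1$.
\end{proof}

\subsection{The mapping torus}
\label{mapping}

\begin{const}
\label{mapping.1}
Let $\tau$ act on $\G_m=\Spec(\C[t^{\pm 1}])$ by $\tau^*t=\omega t$.
We set
\[
P:=(W\times \G_m)/\langle \tau\rangle,
\quad
F:=(Z\times \G_m)/\langle \tau\rangle,
\quad
s:=t^3.
\]
The action is free,
so $P$ is a smooth fourfold.
The map $s\colon P\to \G_m$ is a fiber bundle with fiber $W$ and monodromy $\tau^{\pm 1}$.
Since $\tau$ fixes $Z$ pointwise,
the smooth closed surface $F\subset P$ is isomorphic to $Z\times \Spec(\C[s^{\pm 1}])$.
Let $\zeta\in H_1(F)$ be the image of a generator of $H_1(Z)$.
\end{const}

\begin{prop}
\label{mapping.2}
The variety $P$ is birational to $Y\times \P^2$.
\end{prop}
\begin{proof}
We have $P\simeq (L\times \G_m)/G$,
where $G$ acts on $\G_m$ through $G/N$.
The map $L\times \G_m\to X$ is a $G$-equivariant $\G_m^2$-torsor.
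Hence $P\to X/G$ is a $\G_m^2$-torsor over the image of the locus where $G$ acts freely.
Such a torsor is Zariski locally trivial.
\end{proof}

\begin{prop}
\label{mapping.3}
The variety $P$ satisfies the following properties.
\begin{enumerate}
\item[\textup{(1)}]
$H_i(P)\simeq \Z$ for $i=0,1,5,6$, and $H_i(P)=0$ otherwise.
The map $s_*\colon H_1(P)\to H_1(\G_m)$ is an isomorphism.
\item[\textup{(2)}]
The intersection map $H_6(P)\to H_2(F)$ is an isomorphism,
and the intersection map $H_5(P)\to H_1(F)$ sends a generator to $\pm \zeta$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a $G$-invariant hermitian metric on $\cL$,
and let $\Sigma\subset W$ be the image of the unit circle bundle.
It is a closed connected orientable $5$-manifold,
and $W\simeq \Sigma\times \R$ equivariantly.
Since $\tau$ has odd order,
it acts trivially on $H_5(W)\simeq \Z$.
By Proposition \ref{cone.4} and Poincar\'e duality on $\Sigma$,
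$\tau_*-1$ is an automorphism of $H_i(W)$ for $1\leq i\leq 4$.
The Wang sequence of $s\colon P\to \G_m$ now gives (1),
and it shows that $[\Sigma]$ generates $H_5(P)$.

Consider the closed orientable $6$-manifold $P_0:=(\Sigma\times S^1)/\langle \tau\rangle$ and the $2$-torus $F_0:=F\cap P_0$.
The pair $(P,F)$ is diffeomorphic to $(P_0,F_0)\times \R^2$.
Hence the intersection map sends $[P_0]$ to $\pm [F_0]$.
The fiber $\Sigma$ meets $F_0$ transversally in the circle $\Sigma\cap Z$,
so $[\Sigma]$ goes to $\pm \zeta$.
This shows (2).
\end{proof}

\section{An acyclic fourfold}

We keep the notation of \S \ref{torus},
and we fix $z$, $f_1$, $f_2$, $f_3$, and $g$ as in Lemma \ref{cone.3}.
In \S \ref{insert},
we add a divisor to $P$ by two affine modifications in the sense of \cite{KZ}.
In \S \ref{homology},
we show that the complement of the closure of $F$ is $\Z$-acyclic.

\subsection{Inserting a divisor}
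\label{insert}

\begin{const}
\label{insert.1}
Give the local coordinate $f_j$ the weight $j$.
For $k\in \Z$,
let $\fa_k\subset R$ be the ideal of functions whose Taylor series at $z$ involves only monomials of weight at least $k$.
We set
\[
\cR:=\bigoplus_{k\in \Z}\fa_kt^{-k}\subset R[t^{\pm 1}].
\]
The $R$-algebra $\cR$ is generated by $t$ and $\fa_jt^{-j}$ for $j=1,2,3$.
Indeed, for $k>0$,
the coefficients of $t^{-k}$ in the subalgebra that they generate form an ideal that contains $\fa_1^k$ and agrees with $\fa_k$ locally at $z$.

By Lemma \ref{cone.3}(i), $\tau$ acts on $\cR$.
Let $A:=\cR^{\tau}$ be the ring of invariants,
which is a finitely generated $\C$-algebra.
It contains $s=t^3$ and
\[
u_j:=f_jt^{-j}
\quad (j=1,2,3).
\]
We have $\Spec(A[1/s])=(C\times \G_m)/\langle \tau\rangle$.
\end{const}

\begin{lem}
\label{insert.2}
We have $A/sA=\C[u_1,u_2,u_3]$,
and the morphism
\[
\psi:=(s,u_1,u_2,u_3)\colon \Spec(A)\to \A^4
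\]
is \'etale along $\{s=0\}$.
The image in $A/sA$ of an invariant function $h\in R^\tau$ is the constant $h(z)$.
\end{lem}
\begin{proof}
The ring $\cR/t\cR=\bigoplus_k \fa_k/\fa_{k+1}$ is the polynomial ring on the invariant elements $u_1$, $u_2$, and $u_3$.
Hence $\tau$ acts on $t^j\cR/t^{j+1}\cR$ by $\omega^j$.
Taking invariants is exact,
so we have
\[
A/sA=(\cR/t^3\cR)^\tau=\cR/t\cR.
\]
Thus $\{s=0\}$ is a smooth Cartier divisor in $\Spec(A)$ with coordinates $u_1$, $u_2$, and $u_3$,
which implies the claim on $\psi$.
The last claim holds since $h-h(z)\in \fa_1\subset t\cR$.
\end{proof}

\begin{const}
\label{insert.3}
Consider the affine scheme
\[
M^+:=\Spec(A)\times_{\A^4}Q
=
\Spec\bigl(A[v]/(sv+u_1u_3-u_2(1-u_2))\bigr)
\]
with the projection $\varphi\colon M^+\to Q$.
We set $E:=\{s=0\}\subset M^+$.
By Lemma \ref{insert.2},
$\varphi$ is \'etale along $E$ and maps $E$ isomorphically onto the divisor $\{s=0\}$ of $Q$.
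Hence $M^+$ is smooth along $E$,
the function $s$ has a simple zero along $E$,
and
\begin{equation}
\label{insert.3.1}
E\simeq \{u_1u_3=u_2(1-u_2)\}\times \A^1.
\end{equation}

We have $M^+-E=(C\times \G_m)/\langle \tau\rangle=P\sqcup O$,
where $O$ is the image of $\{o\}\times \G_m$.
By averaging,
we can choose $h\in R^\tau$ such that $h(z)=1$ and $h$ vanishes on the $\tau$-stable closed subset $Z'\cup \{o\}$ of $C$.
Lemma \ref{insert.2} shows that $h=1$ on $E$.
In particular, $O$ is closed in $M^+$.
We set
\[
M:=M^+-O=P\sqcup E,
\]
which is a smooth connected fourfold.

Let $\ol{F}\subset M$ be the reduced zero locus of $(u_1,u_2,v+g)$,
and we set
\[
U:=M-\ol{F}.
\]
\end{const}

\begin{prop}
\label{insert.4}
The above varieties satisfy the following properties.
\begin{enumerate}
\item[\textup{(1)}]
$\ol{F}\cap P=F$,
and $U$ is the complement of the zero locus of $(u_1,u_2,v+g)$ in $M^+$.
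\item[\textup{(2)}]
$\ol{F}$ and $\varphi^{-1}(\Lambda)$ agree as sets in the neighborhood $\{h\neq 0\}$ of $E$.
\item[\textup{(3)}]
$\ol{F}$ is a smooth connected surface meeting $E$ transversally in a curve isomorphic to $\A^1$.
\end{enumerate}
\end{prop}
\begin{proof}
On $M^+-E$,
the equations $u_1=u_2=0$ are equivalent to $f_1=f_2=0$,
and they force $v=0$.
By Lemma \ref{cone.3}(iv),
the zero locus of $(u_1,u_2,v+g)$ in $M^+-E$ is $F\cup O$.
This shows (1).

The same remark and Lemma \ref{cone.3}(iii) show that $\varphi^{-1}(\Lambda)$ agrees with $F$ on $\{h\neq 0\}-E$.
On $E$, we have $g=0$ by Lemma \ref{insert.2}.
This shows (2).

The plane $\Lambda$ has coordinates $s$ and $u_3$,
and $\varphi$ is \'etale along $E$.
Hence (3) follows from (1) and (2).
\end{proof}

\subsection{Proof of acyclicity}
\label{homology}

\begin{lem}
\label{homology.1}
The homology groups of $M$ and $\ol{F}$ are as follows.
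\begin{enumerate}
\item[\textup{(1)}]
$H_i(M)=0$ for $i=1,2,3$, and $H_4(M)\simeq \Z$.
For $i\geq 5$, the map $H_i(P)\to H_i(M)$ is an isomorphism.
\item[\textup{(2)}]
$H_1(\ol{F})$ is freely generated by the image of $\zeta$.
For $i\geq 2$, the map $H_i(F)\to H_i(\ol{F})$ is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
The smooth affine quadric surface in \eqref{insert.3.1} is homotopy equivalent to $S^2$.
Hence $H_i(M,P)\simeq H_{i-2}(E)$ is $\Z$ for $i=2,4$ and $0$ otherwise.
The boundary map $H_2(M,P)\to H_1(P)$ sends a generator to a meridian of $E$.
Since $s$ has a simple zero along $E$,
this map is an isomorphism by Proposition \ref{mapping.3}(1).
Together with $H_2(P)=H_3(P)=H_4(P)=0$,
the exact sequence of the pair $(M,P)$ gives (1).

By Proposition \ref{insert.4}(3),
$H_i(\ol{F},F)$ is $\Z$ for $i=2$ and $0$ otherwise.
The image of a generator in $H_1(F)$ is a loop along which $s$ has winding number $\pm 1$.
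This loop and $\zeta$ form a basis of $H_1(F)$,
which gives (2).
\end{proof}

\begin{lem}
\label{homology.2}
The intersection map $H_4(M)\to H_0(\ol{F})$ is an isomorphism.
\end{lem}
\begin{proof}
Both groups are isomorphic to $\Z$.
Hence it suffices to find a $4$-sphere in $M$ meeting $\ol{F}$ transversally in exactly one point.

For $\epsilon>0$,
let $S_\epsilon\subset Q$ be the subset given by
\[
v=\epsilon^{-2}\,\ol{s},
\quad
u_3=\ol{u_1},
\quad
u_2\in \R.
\]
The equation of $Q$ becomes
\[
\epsilon^{-2}\lvert s\rvert^2+\lvert u_1\rvert^2+(u_2-\tfrac12)^2=\tfrac14,
\]
so $S_\epsilon$ is a $4$-sphere.
It meets $\Lambda$ only at the origin.
There, $s$, $v$, $u_1$, and $u_3$ are local coordinates of $Q$.
The tangent spaces of $S_\epsilon$ and $\Lambda$ are $\{v=\epsilon^{-2}\ol{s},\ u_3=\ol{u_1}\}$ and $\{v=u_1=0\}$,
so the intersection is transversal.

It remains to lift $S_\epsilon$ to $M$.
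Consider the compact subset
\[
K:=\{s=0,\ \lvert u_1\rvert,\lvert u_2\rvert,\lvert u_3\rvert\leq 1\}
\]
of $\Spec(A)$.
By Lemma \ref{insert.2},
$\psi$ is injective on $K$ and is a local biholomorphism at every point of $K$.
Hence $\psi$ maps an open neighborhood $\Omega\subset \{h\neq 0\}$ of $K$ biholomorphically onto an open subset of $\A^4$.
By base change,
$\varphi$ maps the preimage of $\Omega$ in $M$ biholomorphically onto the preimage of $\psi(\Omega)$ in $Q$.
This identifies $\ol{F}$ with $\Lambda$ there by Proposition \ref{insert.4}(2).

On $S_\epsilon$,
we have $\lvert s\rvert\leq \epsilon/2$ and $\lvert u_j\rvert\leq 1$.
Hence $S_\epsilon$ lies over $\psi(\Omega)$ if $\epsilon$ is small enough,
and its lift is the desired sphere.
\end{proof}

\begin{thm}
\label{homology.3}
The variety $U$ is a $\Z$-acyclic smooth quasi-affine fourfold birational to $Y\times \P^2$.
\end{thm}
\begin{proof}
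The variety $U$ is open in the affine scheme $M^+$ and in the smooth fourfold $M$.
It is birational to $Y\times \P^2$ by Proposition \ref{mapping.2}.

Consider the exact sequence
\[
\cdots\to H_{i+1}(M)\to H_{i-3}(\ol{F})\to H_i(U)\to H_i(M)\to H_{i-4}(\ol{F})\to \cdots.
\]
We need to show that the intersection map $H_i(M)\to H_{i-4}(\ol{F})$ is an isomorphism for every $i>0$.
For $i=1,2,3$ and $i\geq 7$,
both sides vanish by Proposition \ref{mapping.3}(1) and Lemma \ref{homology.1}.
The case $i=4$ is Lemma \ref{homology.2}.
For $i=5,6$,
the intersection maps for $(P,F)$ and $(M,\ol{F})$ commute with the open immersions $P\to M$ and $F\to \ol{F}$.
Proposition \ref{mapping.3}(2) and Lemma \ref{homology.1} finish the proof.
\end{proof}

\section{Contractible varieties}

A simply connected $\Z$-acyclic manifold is contractible by the theorems of Hurewicz and Whitehead,
so only the fundamental group is left.
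In \S \ref{pi},
we show that $U$ is simply connected for a suitable choice of $\tau$ and $x$.
In \S \ref{extra},
we give another argument that costs one dimension but does not use Theorem \ref{intro.1}(4).

\subsection{The fundamental group}
\label{pi}

Let $b\in \Gamma$ be an element of order $3$.
It fixes a point $\widetilde{x}\in \B$.
Since $\Pi$ is torsion free,
the image $\tau$ of $b$ in $G$ has order $3$,
and it fixes the image $x\in X$ of $\widetilde{x}$.
Throughout this subsection,
$U$ is the fourfold associated with this pair $(\tau,x)$.

\begin{prop}
\label{pi.1}
The quotient of $\pi_1(U)$ by its center is a quotient of $\Gamma/\langle\!\langle b\rangle\!\rangle$,
where $\langle\!\langle b\rangle\!\rangle$ denotes the normal closure of $b$.
\end{prop}
\begin{proof}
Since $\ol{F}$ has complex codimension $2$ in $M$,
we have $\pi_1(U)\simeq \pi_1(M)$.
The map $\pi_1(P)\to \pi_1(M)$ is surjective.

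We set $\widetilde{P}:=(\B\times_X L)\times \G_m$,
on which $\Gamma$ acts diagonally.
The map $\widetilde{P}\to P$ is a Galois covering with group $\Gamma$,
so we have an exact sequence
\[
1\to \pi_1(\widetilde{P})\to \pi_1(P)\to \Gamma\to 1.
\]
The space $\widetilde{P}$ is a $\G_m^2$-torsor over the contractible space $\B$.
Hence $\pi_1(\widetilde{P})$ is the image of $\pi_1(\G_m^2)$ under an orbit map.
The action of the connected group $\G_m^2$ descends to $P$,
so this image is central in $\pi_1(P)$.

It remains to find a loop in $P$ that maps to a conjugate of $b^{\pm 1}$ and is null-homotopic in $M$.
Let $\mu$ be a loop generating the fundamental group of the curve
\[
(\{z\}\times \G_m)/\langle \tau\rangle=\Spec(\C[s^{\pm 1}])\subset P.
\]
Let $\widetilde{z}\in \B\times_X L$ be the point over $\widetilde{x}$ and $z$.
It is fixed by $b$ by Lemma \ref{cone.1}(ii).
Hence $\mu$ lifts to a path from $(\widetilde{z},1)$ to $(\widetilde{z},\omega^{\pm 1})=b^{\pm 1}(\widetilde{z},1)$,
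and $\mu$ maps to $b^{\pm 1}$.

On the other hand,
evaluation at $z$ sends $\cR$ into $\C[t]$ and sends every $u_j$ to $0$.
Together with $v\mapsto 0$,
this extends the above curve to a morphism $\Spec(\C[s])\to M$.
Hence $\mu$ is null-homotopic in $M$.
\end{proof}

\begin{thm}
\label{pi.2}
Let $b$ be the generator of order $3$ in \textup{Theorem \ref{intro.1}(4)}.
Then $U$ is contractible.
\end{thm}
\begin{proof}
The group $\Gamma/\langle\!\langle b\rangle\!\rangle$ is cyclic,
so $\pi_1(U)$ is abelian by Proposition \ref{pi.1}.
Hence $\pi_1(U)\simeq H_1(U)=0$ by Theorem \ref{homology.3}.
Thus $U$ is simply connected and $\Z$-acyclic.
\end{proof}

Jouanolou's device \cite{Jou} needs only two more dimensions here.

\begin{cor}
\label{pi.3}
There exists a contractible smooth affine sixfold birational to $Y\times \P^4$.
\end{cor}
\begin{proof}
With $U$ as in Theorem \ref{pi.2},
consider the closed subscheme
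\[
U':=\{u_1y_1+u_2y_2+(v+g)y_3=1\}
\]
of the affine scheme $M^+\times \A^3$.
By Proposition \ref{insert.4}(1),
the projection to $M^+$ makes $U'$ a Zariski locally trivial $\A^2$-bundle over $U$.
Hence $U'$ is smooth, contractible, and birational to $U\times \A^2$.
\end{proof}

\subsection{Adding one dimension}
\label{extra}

\begin{prop}
\label{extra.1}
Let $V$ be a $\Z$-acyclic smooth quasi-projective variety whose smooth projective compactifications are simply connected.
Then $V\times \A^1$ is birational to a contractible smooth quasi-projective variety.
\end{prop}
\begin{proof}
We may assume $n:=\dim V>0$.
Choose a smooth projective compactification $\ol{V}$ such that $D:=\ol{V}-V$ is a divisor,
and let $D_1,\ldots,D_r$ be its components.
Let $s$ be the coordinate of $\A^1$.

For $1\leq i\leq r$,
choose a smooth point $p_i$ of $D$ on $D_i$ and local coordinates $x_1,\ldots,x_n$ at $p_i$ such that $D=\{x_1=0\}$.
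Blow up $(p_i,i)$ in $\ol{V}\times \A^1$.
In the chart $x_j=(s-i)y_j$,
blow up the point given by $s=i$ and $(y_1,\ldots,y_n)=(1,0,\ldots,0)$.
This point lies on neither the strict transform of $D\times \A^1$ nor that of $\ol{V}\times \{i\}$.

After doing this for all $i$,
remove the strict transforms of $D\times \A^1$,
of the divisors $\ol{V}\times \{i\}$,
and of the exceptional divisors of the first blow-ups.
We obtain a smooth quasi-projective variety
\[
V'=V_0\sqcup E_1\sqcup \cdots \sqcup E_r,
\quad
V_0:=V\times (\A^1-\{1,\ldots,r\}),
\]
where the $E_i\simeq \A^n$ are disjoint divisors.
Both $x_1$ and $s-i$ have a simple zero along $E_i$.
Hence a meridian of $E_i$ is conjugate in $\pi_1(V_0)$ to $(\gamma_i,\sigma_i)$,
where $\gamma_i\in \pi_1(V)$ is a meridian of $D_i$,
and $\sigma_1,\ldots,\sigma_r$ are the standard free generators of $\pi_1(\A^1-\{1,\ldots,r\})$.

The reduced homology of $V_0$ is concentrated in degree $1$,
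and these meridians form a basis of it.
The exact sequence of the pair $(V',V_0)$ shows that $V'$ is $\Z$-acyclic.

In $\pi_1(V')$, we have $\gamma_i=\sigma_i^{-1}$.
Hence $\pi_1(V)\to \pi_1(V')$ is surjective.
The image of $\gamma_i$ is central since $\sigma_i$ commutes with $\pi_1(V)$.
The elements $\gamma_i$ normally generate $\pi_1(V)$ since $\ol{V}$ is simply connected.
It follows that $\pi_1(V')$ is abelian,
so it is trivial.
\end{proof}

The next result uses only the properties (1)--(3) in Theorem \ref{intro.1}.

\begin{cor}
\label{extra.2}
There exists a contractible smooth quasi-projective fivefold birational to $Y\times \P^3$.
There also exists a contractible smooth affine variety stably birational to $Y$.
\end{cor}
\begin{proof}
The fundamental group is a birational invariant of smooth projective varieties,
and $Y\times \P^2$ is simply connected.
Apply Proposition \ref{extra.1} to the fourfold in Theorem \ref{homology.3} to obtain the first claim.
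By \cite[Lemme 1.5]{Jou},
this fivefold carries a torsor under a vector bundle whose total space is affine.
This shows the second claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
{\sc A.~Asok and B.~Doran}, {\em On unipotent quotients and some $\mathbb{A}^1$-contractible smooth schemes}, Int. Math. Res. Pap. IMRP (2007), Art. ID rpm005.

\bibitem{AO}
{\sc A.~Asok and P.~A. {\O}stv{\ae}r}, {\em $\mathbb{A}^1$-homotopy theory and contractible varieties: a survey}, in Homotopy theory and arithmetic geometry---motivic and Diophantine aspects, vol.~2292 of Lecture Notes in Math., Springer, 2021, pp.~145--212.

\bibitem{CS}
{\sc D.~I. Cartwright and T.~Steger}, {\em Enumeration of the 50 fake projective planes}, C. R. Math. Acad. Sci. Paris, 348 (2010), pp.~11--13, with the authors' accompanying online data files.

\bibitem{GKMS}
{\sc S.~Galkin, L.~Katzarkov, A.~Mellit, and E.~Shinder}, {\em Minifolds and phantoms}.
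\newblock Preprint, arXiv:1305.4549, 2013.

\bibitem{GP}
{\sc R.~V. Gurjar and C.~R. Pradeep}, {\em $\mathbb{Q}$-homology planes are rational. III}, Osaka J. Math., 36 (1999), pp.~259--335.

\bibitem{GS}
{\sc R.~V. Gurjar and A.~R. Shastri}, {\em On the rationality of complex homology $2$-cells. I, II}, J. Math. Soc. Japan, 41 (1989), pp.~37--56 and 175--212.

\bibitem{Ish}
{\sc M.-N. Ishida}, {\em An elliptic surface covered by Mumford's fake projective plane}, Tohoku Math. J., 40 (1988).

\bibitem{Jou}
{\sc J.-P. Jouanolou}, {\em Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in Algebraic $K$-theory I, vol.~341 of Lecture Notes in Math., Springer, 1973, pp.~293--316.

\bibitem{KS}
{\sc S.~Kaliman and N.~Saveliev}, {\em $\mathbb{C}_+$-actions on contractible threefolds}, Michigan Math. J., 52 (2004), pp.~619--625.

\bibitem{KZ}
{\sc S.~Kaliman and M.~Zaidenberg}, {\em Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups, 4 (1999), pp.~53--95.

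\bibitem{Keum06}
{\sc J.~Keum}, {\em A fake projective plane with an order 7 automorphism}, Topology, 45 (2006), pp.~919--927.

\bibitem{Keum08}
{\sc J.~Keum}, {\em Quotients of fake projective planes}, Geom. Topol., 12 (2008), pp.~2497--2515.

\bibitem{Kol}
{\sc J.~Koll\'ar}, {\em Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q., 4 (2008), pp.~203--236.

\bibitem{LR}
{\sc H.~Liu and B.~Roy}, {\em Vector bundles on rational topologically contractible affine threefolds}.
\newblock Preprint, arXiv:2607.05444, 2026.

\bibitem{Ram}
{\sc C.~P. Ramanujam}, {\em A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. (2), 94 (1971), pp.~69--88.

\bibitem{Win}
{\sc J.~Winkelmann}, {\em On free holomorphic $\mathbb{C}$-actions on $\mathbb{C}^n$ and homogeneous Stein manifolds}, Math. Ann., 286 (1990), pp.~593--612.

\bibitem{Zee}
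{\sc E.~C. Zeeman}, {\em Twisting spun knots}, Trans. Amer. Math. Soc., 115 (1965), pp.~471--495.

\end{thebibliography}

\end{document}
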